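# The motivic sphere is $\mathbb A^1$-invariant in characteristic $p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Annala, Hoyois and Iwasa asked whether the unit of their category of non-$\mathbb A^1$-invariant motivic spectra is $\mathbb A^1$-invariant over regular schemes. In characteristic $p$ this was known only after inverting $p$, or assuming resolution of singularities. We prove it integrally and unconditionally for all regular $\mathbb F_p$-schemes.

## 1. Introduction

Annala, Hoyois and Iwasa [AHI1] attach to a scheme $S$ a category $\mathrm{MS}_S$ of motivic spectra in which the affine line is not contracted. Hodge, crystalline and prismatic cohomology are representable in it. Its $\mathbb A^1$-invariant objects form the Morel–Voevodsky category $\mathrm{SH}(S)$. They asked whether the unit $\mathbf 1_S$ is itself $\mathbb A^1$-invariant when $S$ is regular noetherian [AHI2, Remark 1.6].

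The best previous results are these.

- Hoyois [Ho] proved $\mathbf 1^+_{\mathbb Q}=\mathrm H\mathbb Q$, which settles that rational summand.
- Burghardt [Bu, Theorem 3.1.1] proved that, for $S$ regular and locally noetherian, $\mathbf 1_S$ becomes $\mathbb A^1$-invariant after inverting the primes that are not invertible on $S$. This settles characteristic $0$. In characteristic $p$ it gives $\mathbf 1_S[1/p]$.
- Park [P2] proved $\mathrm{MS}_S\simeq\mathrm{logSH}(S)$. Using [P1], he deduced the integral statement over perfect fields *that admit resolution of singularities* [P2, Corollary 1.2].

We settle the $p$-primary part in characteristic $p$, without resolution of singularities.

**Theorem A.** *Let $p$ be any prime and $S$ a regular locally noetherian $\mathbb F_p$-scheme. Then $\mathbf 1_S\in\mathrm{MS}_S$ is $\mathbb A^1$-invariant.*

Together with Burghardt's theorem, this answers the question for every regular scheme over a field. We do not treat mixed characteristic.

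**Corollary B.** *Let $S$ be a regular noetherian scheme over a field.*

1. *Every colimit of dualizable objects of $\mathrm{MS}_S$ is $\mathbb A^1$-invariant. This includes smooth projective $S$-schemes and the spectrum $\mathrm{MGL}$ of [AHI1], which therefore equals Voevodsky's.*
2. *The motivic stable stems of $\mathrm{MS}_S$, $\mathrm{logSH}(S)$ and $\mathrm{SH}(S)$ agree. In particular, $\pi_0\mathrm{End}(\mathbf 1_K)=\mathrm{GW}(K)$ in $\mathrm{MS}_K$ for every field $K$.*
3. *Every $E\in\mathrm{MS}_S$ receives a map from an $\mathbb A^1$-invariant spectrum that is an equivalence on all smooth projective $S$-schemes.*

**Method.** Let $L$ be $\mathbb A^1$-localisation, and put
$$R=L\mathbf 1,\qquad \Phi=\mathrm{fib}(\mathbf 1\to R).$$
We prove $\Phi=0$ by a Hurewicz argument.

The starting point is the idea of Bouis and Kundu [BK], who build on Ayoub's weak connectivity. One first controls *perverse* connectivity, which allows the loss of one degree per dimension. One then recovers true connectivity from a Gersten theorem. We apply this to $\mathbb P^1$-loops and blow-ups instead of $\mathbb A^1$-localisation. This gives a homotopy t-structure on $\mathrm{MS}_k$ and identifies $\pi_0\mathbf 1$ with Milnor–Witt K-theory (§§3–4). A logarithmic analogue of the t-structure is due to Binda and Merici [BM].

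It then suffices to show that $\Phi$ is killed by tensoring with mod $p$ Milnor K-theory and, for $p=2$, with Witt theory. The two main new tools, Theorems 5.1 and 6.1, reduce this to statements about valuation rings, which we check in §7. The use of valuation rings in place of resolution follows [KM, KST, EM].

## 2. Conventions and cited results

Categories are $\infty$-categories and degrees are homological. A scheme $X$ also denotes its suspension spectrum $\Sigma^\infty_+X$. For a presheaf of spectra $F$ on smooth schemes, $\Sigma^\infty F$ is its image in $\mathrm{MS}$. Presheaves are extended to cofiltered limits of schemes by filtered colimits. Put $\mathbb G=\Sigma^{-1}\mathrm{fib}(\mathbb P^1\to\mathbf 1)$; it is invertible in $\mathrm{MS}$.

The subcategory $\mathrm{SH}\subset\mathrm{MS}$ is closed under limits, colimits and tensoring with dualizable objects. It is preserved by $f_*$, and by $f^*$ for smooth $f$. Membership in it is Zariski local. The functor $L:\mathrm{MS}\to\mathrm{SH}$ is symmetric monoidal. We also use the following results.

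**(M1)** [AHI1] Over a qcqs base, the objects $\mathbb G^n\otimes X$, with $n\in\mathbb Z$ and $X$ smooth of finite presentation, are compact generators. The assignment $S\mapsto\mathrm{MS}_S$ satisfies Nisnevich descent and is continuous along cofiltered limits with affine transition maps. For smooth $f$, the functor $f^*$ has a left adjoint $f_\sharp$ satisfying base change and the projection formula.

**(M2)** [AHI1, Theorem 4.1, Corollary 4.11] In $\mathrm{MS}$, the inclusion $\mathbb A^1\to\mathbb P^1$ is homotopic to the constant map at $\infty$. In particular, the points $0$ and $\infty$ are homotopic.

**(M3)** [AHI2, Theorem 1.1] For $f$ smooth and projective, $f_\sharp\simeq f_*\Sigma^{\Omega_f}$. Hence $f_\sharp$ preserves $\mathbb A^1$-invariant objects.

**(M4)** [Ho, §§2–4] The Mayer–Vietoris boundary $\partial:\mathbb G\to\mathbb G_m$ has a retraction $r$ in $\mathrm{MS}$. The symbols $[u]=r\circ u$ of units, and a Hopf map $\eta:\mathbb G\to\mathbf 1$, lift Morel's elements and satisfy the Milnor–Witt relations. The swap on $\mathbb G\otimes\mathbb G$ is $\epsilon=-1-\eta[-1]$.

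**(M5)** [AI, §1] Let $\mathcal V$ be the category of Nisnevich sheaves of spectra on smooth $k$-schemes, and put $F_{-1}=\underline{\mathrm{Hom}}(\mathbb G,F)$. Consider modules $(E_n)_{n\ge0}$ over $\mathrm{Sym}(\mathbb G)=(\mathbb G^{\otimes n})_n$ in symmetric sequences in $\mathcal V$. Then $\mathrm{MS}_k$ is the full subcategory of those for which $E_n\simeq(E_{n+1})_{-1}$ and each $E_n$ satisfies excision for smooth blow-ups. Here $E_n(X)=\mathrm{map}(X,\mathbb G^n\otimes E)$, which defines $E_n$ for all $n\in\mathbb Z$.

## 3. Perverse connectivity and the homotopy t-structure

Let $k$ be an infinite field. For $F\in\mathcal V$ write $F_Z(Y)=\mathrm{fib}(F(Y)\to F(Y-Z))$. For a point $x$ of codimension $c$ on a smooth scheme $X$, with local scheme $X_x$, put
$$F\{x\}=\Sigma^cF_x(X_x).$$
The coniveau filtration of $F_Z(Y)$ is finite, with layers
$$\bigoplus_{z\in Z,\ \mathrm{codim}_Yz=c}\Sigma^{-c}F\{z\}.\tag{3.1}$$
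So $F=0$ if all $F\{x\}$ vanish, and $F\in\mathcal V_{<0}$ if all $F\{x\}$ lie in degrees $<0$.

All $F\{x\}$ are connective exactly when $F$ is $(-c)$-connective on henselian local schemes of dimension $c$, for every $c$. This is perverse connectivity in the sense of [BK]; compare [BK, Theorem 2.4]. In particular, $F\{x\}$ is connective for $F\in\mathcal V_{\ge0}$. Indeed, it can be computed on the henselisation, whose punctured spectrum has Nisnevich cohomological dimension at most $c-1$.

In the next three lemmas, $F=E_n$ for some $E\in\mathrm{MS}_k$ and $n\in\mathbb Z$. We put $F'=\tau_{\ge0}F$ and $F''=\tau_{<0}F$.

**Lemma 3.1.** *$F'\{x\}$ lies in degrees $\ge0$, and $F''\{x\}$ lies in degrees $<0$.*

*Proof.* The first assertion was just shown. Nisnevich excision and (M2) are the hypotheses of the Bloch–Ogus–Gabber theorem [CHK, §5.1 and Theorem 8.3.1]. That theorem says that the Cousin complex with terms $\bigoplus_{\mathrm{codim}\,x=c}\pi_i(F\{x\})$ is a flasque resolution of the sheaf $\pi_iF$, and that it computes Nisnevich cohomology. Hence $(\pi_iF)\{x\}$ is discrete. Now $F''$ is a filtered colimit of finite extensions of the sheaves $\Sigma^i\pi_iF$ with $i<0$. ∎

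**Lemma 3.2.** *$(F')_{-1}=\tau_{\ge0}(F_{-1})$ and $(F'')_{-1}=\tau_{<0}(F_{-1})$.*

*Proof.* Fix $x$ of codimension $c$. For $G\in\mathcal V$, let $\tilde G$ be the fibre of the split surjection
$$\infty^*:G_{\mathbb P^1_x}(\mathbb P^1_{X_x})\to G_x(X_x).$$
Then $G_{-1}\{x\}=\Sigma^{c+1}\tilde G$. The points of $\mathbb P^1_x$ have codimension $c$ or $c+1$. By (3.1) and Lemma 3.1, $\tilde F'$ lies in degrees $\ge-c-1$ and $\tilde F''$ in degrees $\le-c-1$. Consider
$$\pi_{-c-1}\tilde F\longrightarrow\pi_{-c-1}\tilde F''\longrightarrow\pi_{-c-1}F''_{\mathbb A^1_x}(\mathbb A^1_{X_x}).$$
The first map is surjective, by the bound on $\tilde F'$. The second is injective, because the removed point has codimension $c+1$ and so contributes only in degrees $\le-c-2$. The composite is zero by (M2). So the middle group vanishes.

Thus $(F')_{-1}\{x\}$ lies in degrees $\ge0$ and $(F'')_{-1}\{x\}$ in degrees $<0$. In particular $(F'')_{-1}\in\mathcal V_{<0}$, so the map $\tau_{\ge0}(F_{-1})\to F_{-1}$ lifts to $(F')_{-1}$. Apply Lemma 3.1 to $F_{-1}=E_{n-1}$. At each $x$, the lift becomes a map between two connective covers of $F_{-1}\{x\}$. It is therefore an equivalence. ∎

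**Lemma 3.3.** *$F'$ and $F''$ satisfy excision for smooth blow-ups.*

*Proof.* By the proof of [AHI1, Proposition 2.2], excision in codimension $m$ follows from excision for $X\times0\subset X\times\mathbb A^m$, for all smooth $X$. The cases $m\le1$ are trivial.

Let $m=2$. Let $B\to\mathbb A^2$ be the blow-up of the origin, with exceptional curve $C$. For $G\in\mathcal V$, let $\Theta G\in\mathcal V$ be the total fibre of $G$ on the blow-up square. There is a fibre sequence
$$(\Theta G)\{x\}\to\Sigma^c\,\mathrm{fib}\big(G_{x\times0}(X_x\times\mathbb A^2)\to G_{x\times C}(X_x\times B)\big)\to\Sigma^{-2}G_{-1}\{x\}.$$
The point $x\times0$ has codimension $c+2$, and the points of $x\times C$ have codimension $c+1$ or $c+2$. The preceding estimates put $(\Theta F')\{x\}$ in degrees $\ge-3$ and $(\Theta F'')\{x\}$ in degrees $\le-3$. Since $\Theta F=0$, we have $\Theta F'\simeq\Sigma^{-1}\Theta F''$. So both vanish.

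For $m\ge3$ we use induction and a standard factorisation of blow-ups. Let $\ell\subset\mathbb A^m$ be a line through $0$, and let $B_0$ and $B_\ell$ be the blow-ups of $0$ and $\ell$. Let $B$ be the blow-up of $B_0$ in the strict transform of $\ell$. It is also the blow-up of $B_\ell$ in its fibre over $0$, which has codimension $2$.

For a map $f$ of $\mathbb A^m$-schemes, let $\theta(f)$ be the total fibre of our sheaf on the square formed by $f$ and its fibre over $0$. Consider
$$\theta(B_\ell\to\mathbb A^m)\to\theta(B\to\mathbb A^m)\to\theta(B\to B_0)\to\theta(\ell\times\mathbb P^{m-2}\to\ell).$$
The first map is an equivalence by excision in codimension $2$. The last map and the whole composite are equivalences by excision in codimension $m-1$. So the middle map is an equivalence, and its fibre $\theta(B_0\to\mathbb A^m)$ is zero. ∎

**Theorem 3.4.** *There is a t-structure on $\mathrm{MS}_k$ with $(\tau_{\ge0}E)_n=\tau_{\ge0}(E_n)$. Its connective part is generated under colimits and extensions by the objects $\mathbb G^n\otimes X$. In particular, $\mathbf 1$ is connective, tensor products of connective objects are connective, and homotopy objects detect zero.*

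*Proof.* The objects $\mathbb G^m\otimes X$ with $m\ge0$ generate the connective part of a second t-structure on $\mathcal V$. It is compatible with $\otimes$, and $\mathbb G$ is connective for it. So it induces a termwise t-structure on $\mathrm{Sym}(\mathbb G)$-modules.

For $E\in\mathrm{MS}_k$, Lemma 3.2 gives $\underline{\mathrm{Hom}}(\mathbb G^m,\tau_{<0}E_n)=\tau_{<0}E_{n-m}$. Hence the usual truncations of $E_n$ are also its truncations for the second t-structure. By Lemmas 3.2 and 3.3, the truncated modules lie in $\mathrm{MS}_k$. So the t-structure restricts to $\mathrm{MS}_k$. Its negative part is the right orthogonal of the objects $\mathbb G^n\otimes X$, which gives the description of its connective part. ∎

The proof also describes maps between objects $M,M'$ of the heart. They are the sequences of $\Sigma_n$-equivariant sheaf maps $M_n\to M_n'$ that commute with the bonding maps $\mathbb G\otimes M_n\to M_{n+1}$.

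## 4. The zeroth homotopy object of the sphere

**From here through §7, $k$ is a countably infinite perfect field of characteristic $p$.**

By Morel [Mo], $R$ is connective, and $\mathbf K:=\pi_0R$ has as its terms the unramified Milnor–Witt sheaves $\mathbf K_n$.

Call a sheaf $M$ *unramified* if, for connected smooth $X$, the group $M(X)$ embeds in $M(k(X))$ as the intersection of the groups $M(\mathcal O_{X,x})$ over the points of codimension one.

**Lemma 4.1.** *Let $\mathbf B_*$ be a sheaf of graded rings with unramified terms. Suppose given $\eta\in\mathbf B_{-1}(k)$ and $[-]:\mathbb G_m\to\mathbf B_1$ satisfying the Milnor–Witt relations. Then there is a unique ring map $\mathbf K_*\to\mathbf B_*$ preserving these elements.*

*Proof.* On function fields this is the presentation of Milnor–Witt K-theory. For a local ring $O$ of codimension one, $\mathbf K_*(O)$ is generated by $\eta$ and the symbols of units [Mo, Theorem 3.22]. So it maps to $\mathbf B_*(O)$, compatibly with restriction to the residue field.

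By unramifiedness we obtain maps on all smooth schemes. They commute with dominant morphisms and with inclusions of smooth divisors. Every morphism of smooth schemes is locally a composite of these. ∎

**Theorem 4.2.** *The map $\pi:\pi_0\mathbf 1\to\mathbf K$ is an isomorphism.*

*Proof.* Put $\mathbf B=\pi_0\mathbf 1$. Its terms are unramified by the Cousin resolution. So (M4) and Lemma 4.1 give a ring map $s:\mathbf K_*\to\mathbf B_*$, and $\pi s=\mathrm{id}$ by uniqueness.

On both sides, transpositions act by $\epsilon$. On both sides, the bonding map is $\partial$ followed by $(u,b)\mapsto[u]b$, because $r\partial=\mathrm{id}$. Hence $s$ is a map in the heart. Finally, $s\pi$ fixes $1\in\mathbf B_0(k)=\mathrm{End}(\mathbf B)$, so $s\pi=\mathrm{id}$. ∎

## 5. Singular schemes with $\mathbb A^1$-invariant coefficients

Let $\mathrm{Sch}$ be the category of quasi-projective $k$-schemes, and $\mathrm{Sm}$ the subcategory of smooth ones. Fix $E\in\mathrm{SH}(k)$. All tensor products and all functors $f_\sharp$ are those of $\mathrm{MS}$.

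**Theorem 5.1.** *There is a functor $\mathcal M:\mathrm{Sch}\to\mathrm{MS}_k$ with $\mathcal M(\operatorname{Spec}k)=E$ such that:*

1. *$\mathcal M$ is a cdh cosheaf;*
2. *$\mathcal M(W)\in\mathrm{SH}(k)$ for projective $W$;*
3. *$\mathcal M(X\times W)\simeq X\otimes\mathcal M(W)$, naturally in $(X,W)\in\mathrm{Sm}\times\mathrm{Sch}$.*

A *pair* $(Y,W)$ consists of $Y\in\mathrm{Sm}$ and a closed subscheme $W$. Let $j$ be the inclusion of $Y-W$ and $a_Y$ the structure map of $Y$. Put
$$\Gamma_WE_Y=\mathrm{fib}(E_Y\to j_*j^*E_Y)\in\mathrm{SH}(Y),\qquad m(Y,W)=a_{Y\sharp}\Gamma_WE_Y.$$

Call a map of pairs $q:(Y',W')\to(Y,W)$ *admissible* if $q^*\Gamma_WE_Y\to\Gamma_{q^{-1}W}E_{Y'}$ is an equivalence. Smooth maps are admissible, by smooth base change. It follows that $q$ is admissible whenever the following holds.

$(*)$ Near each point of $W$, one has $W=h^{-1}(W_0)$ for a smooth map $h$ to a smooth scheme and a closed subscheme $W_0$, and $hq$ is smooth.

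For admissible $q$, the space of maps $\Gamma_{W'}E_{Y'}\to q^*\Gamma_WE_Y$ over $E_{Y'}$ is contractible, since $\Gamma$ is a coreflection. So any diagram of pairs, all of whose arrows are admissible, lifts uniquely to the total category of $Y\mapsto\mathrm{MS}_Y$, over the object $(\operatorname{Spec}k,E)$. Applying $(Y,\mathcal F)\mapsto a_{Y\sharp}\mathcal F$ makes $m$ coherently functorial on every such diagram.

**Lemma 5.2.** *If $q:(Y',W')\to(Y,W)$ is smooth and $W'\to W$ is an isomorphism, then $q_\sharp\Gamma_{W'}E_{Y'}\to\Gamma_WE_Y$ is an equivalence.*

*Proof.* We first show that the source is $\mathbb A^1$-invariant. This is local on $Y$, and the source vanishes off $W$. After shrinking $Y$ around a point of $W$, there are an open $U\supset W'$ and an étale $Y$-map $e:U\to\mathbb A^d_Y\subset\mathbb P^d_Y$. The map $W'\to\mathbb P^d_Y$ is a closed immersion, and $W'$ is open and closed in its preimage. After shrinking $U$, the map $e$ is an étale neighbourhood of $W'$.

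By Nisnevich descent, $e^*$ is an equivalence on objects supported on $W'$. So its two adjoints $e_\sharp$ and $e_*$ agree on such objects. The source is therefore $(\mathbb P^d_Y\to Y)_\sharp\,e_*\Gamma_{W'}E_U$, which is $\mathbb A^1$-invariant by (M3).

We can now compute with the six operations of $\mathrm{SH}$ [Ay]. Let $i,i'$ be the closed immersions of $W,W'$. By smooth purity, the source is $q_!\,i'_!\,i'^!\,q^!E_Y=i_!i^!E_Y$, compatibly with the maps to $E_Y$. ∎

Let $\mathcal P$ be the category of pairs and smooth maps. Let $w:\mathcal P\to\mathrm{Sch}$ send $(Y,W)$ to $W$.

**Lemma 5.3.** *For a complete category $\mathcal C$, the functor $w^*:\mathrm{Fun}(\mathrm{Sch},\mathcal C)\to\mathrm{Fun}(\mathcal P,\mathcal C)$ is fully faithful. Its image consists of the functors that invert every $q$ for which $w(q)$ is an isomorphism.*

*Proof.* Let $\mu$ be such a functor. Its right Kan extension $w_*\mu(W)$ is the limit of $\mu$ over the category of triples $(Y_1,W_1,f:W\to W_1)$. Fix a pair $(Y,W)$, and let $\rho:\lim\mu\to\mu(Y,W)$ be the counit.

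Define an endofunctor of the index category by $\gamma(Y_1,W_1,f)=(Y\times Y_1,W,\mathrm{id})$, using the graph embedding of $W$. The two projections give transformations $\mathrm{id}\leftarrow\gamma\to\mathrm{const}$. So the index category is weakly contractible. Since $\mu$ inverts $\gamma\to\mathrm{const}$, we get $\lim\mu\gamma\simeq\mu(Y,W)$.

The transformation $\gamma\to\mathrm{id}$ now gives $b:\mu(Y,W)\to\lim\mu$ with $b\rho\simeq\mathrm{id}$. The composite $\rho b$ is the zigzag of equivalences
$$\mu(Y,W)\leftarrow\mu(Y\times Y,W)\to\mu(Y,W).$$
So $\rho$ is an equivalence. As $w$ is essentially surjective, $w^*$ is conservative, and the lemma follows. ∎

*Proof of Theorem 5.1.* Put $\mathcal M=w_*m$. By the two lemmas, $\mathcal M(W)=m(Y,W)$ for every pair. Taking $Y=\mathbb P^N$, property (2) follows from (M3).

*Property (1).* Clearly $\mathcal M(\emptyset)=0$. On étale $Y$-schemes, $Y'\mapsto m(Y',W\times_YY')$ is a Nisnevich cosheaf. Zariski covers of $W$ extend to covers of $Y$. So do affine Nisnevich covers when $Y$ is affine: lift them by [St, Tag 04D1] and add $Y-W$. These covers generate the topology, so $\mathcal M$ is a Nisnevich cosheaf.

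Next let $W'\to W$ be proper and an isomorphism outside a closed subscheme $Z$, with preimage $Z'$. Embed $W'$ in $Y'=Y\times\mathbb P^N$ over $Y$, and let $q$ be the projection. It suffices to show that
$$q_\sharp\,\mathrm{cofib}(\Gamma_{Z'}E_{Y'}\to\Gamma_{W'}E_{Y'})\longrightarrow\mathrm{cofib}(\Gamma_ZE_Y\to\Gamma_WE_Y)$$
is an equivalence. Both sides are direct images from $Y-Z$; for the left side this uses (M3). Over $Y-Z$ the map is an equivalence by Lemma 5.2.

*Property (3).* Let $\mathcal Q$ be the category of tuples $(X,(Y,W),(Y_1,W_1),f:X\times W\to W_1)$. Its morphisms are the triples $(g,q,q_1)$ compatible with $f$, where $g$ is any map in $\mathrm{Sm}$ and $q,q_1$ are maps in $\mathcal P$. With $Z_f$ the graph of $f$, consider the diagram of spans
$$(X\times Y,\,X\times W)\longleftarrow(X\times Y\times Y_1,\,Z_f)\longrightarrow(Y_1,W_1).$$

All arrows of this diagram are admissible. Those ending on the right are smooth. Those ending on the left satisfy $(*)$ with $h=\mathrm{pr}_Y$. For those ending in the middle, work near a point of $Z_f$. Choose étale coordinates $e$ on $Y_1$, and extend $ef$ locally to $\tilde f:X\times Y\to\mathbb A^d$. Take
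$$h=(\mathrm{pr}_Y,\ e-\tilde f),\qquad W_0=W\times0\subset Y\times\mathbb A^d.$$
Then $Z_f$ is open and closed in $h^{-1}(W_0)$. Both $h$ and $h\circ(g\times q\times q_1)$ are smooth, because $q$ and $q_1$ are. So $(*)$ holds.

Apply $m$. The left term becomes $X\otimes m(Y,W)$ by the projection formula, and the left arrow becomes an equivalence by Lemma 5.2. We get maps $X\otimes m(Y,W)\to m(Y_1,W_1)$, natural on $\mathcal Q$. By the definition of $w_*$, they amount to a natural map
$$X\otimes m(Y,W)\to\mathcal M(X\times W).$$
Evaluating at $(Y_1,W_1)=(X\times Y,X\times W)$ and $f=\mathrm{id}$, Lemma 5.2 shows that it is an equivalence. It descends to $\mathrm{Sm}\times\mathrm{Sch}$ by Lemma 5.3. ∎

Extend $\mathcal M$ by colimits to presheaves of spectra on $\mathrm{Sch}$. It factors through cdh sheafification. Let $u^*$ be left Kan extension along $\mathrm{Sm}\subset\mathrm{Sch}$. Property (3) gives
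$$\mathcal M(u^*F\otimes H)\simeq\Sigma^\infty F\otimes\mathcal M(H).\tag{5.1}$$

## 6. A valuative criterion for $\mathbb A^1$-invariance

Let $F$ be a Nisnevich sheaf of abelian groups on $\mathrm{Sm}$, and $V$ a henselian local $k$-algebra. Put
$$\mathbf LF(V)=\operatorname*{colim}_{P\to V}F(P),$$
where $P$ runs over smooth $k$-algebras and the colimit is taken in spectra. This spectrum is connective. Since Nisnevich covers split over $V$, short exact sequences of sheaves give fibre sequences. Every field $K\supset k$ is ind-smooth, so $\mathbf LF(K)=F(K)$.

**Theorem 6.1.** *Suppose that the following hold for every henselian valuation ring $V$ over $k$.*

- **(V1)** *$\mathbf LF(V)$ is discrete.*
- **(V2)** *For every prime $\mathfrak p$, one has $\mathbf LF(V)\simeq\mathbf LF(V_{\mathfrak p})\times_{\mathbf LF(\kappa(\mathfrak p))}\mathbf LF(V/\mathfrak p)$ in spectra.*
- **(V3)** *If the value group is $p$-divisible, then $\mathbf LF(V)\simeq F(\operatorname{Frac}V)$.*

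*Then $E\otimes\Sigma^\infty F\in\mathrm{SH}(k)$ for every $E\in\mathrm{SH}(k)$.*

Let $G$ be the cdh sheafification of $u^*F$, extended by continuity to qcqs $k$-schemes. Henselian valuation rings are a conservative family of points for the cdh topology on schemes of finite type over $k$ [EHIK]. So $G(V)=\mathbf LF(V)$, and by (V1) the sheaf $G$ takes values in degrees $\le0$.

A finitary cdh sheaf on $k$-schemes that satisfies (V2) sends Milnor squares to cartesian squares [EHIK, Theorem 3.3.4]. This applies to $G$.

**Lemma 6.2.** *Let $O$ be a local $k$-algebra and $t\in O$ a nonzerodivisor. Suppose every finitely generated ideal containing a power of $t$ is generated by a $p$-th power. Then $G(O)\simeq G(O[1/t])$.*

*Proof.* We may assume $t$ is not a unit. Put $\mathfrak q=\bigcap_nt^nO$, so that $\mathfrak q=t\mathfrak q$. In a local ring, if $(a,b)$ is principal then one of $a,b$ divides the other. Hence the elements outside $\mathfrak q$ are the divisors of powers of $t$. They are totally ordered by divisibility, and each is a unit times a $p$-th power.

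So $V=O/\mathfrak q$ is a valuation ring with $p$-divisible value group and fraction field $K=O[1/t]/\mathfrak q$. The square $O=O[1/t]\times_KV$ is a Milnor square. It remains to show $G(V)\simeq G(K)$.

The Nisnevich sheaf $Y\mapsto\mathrm{fib}(G(Y)\to G(Y_K))$ on étale $V$-schemes is bounded above. Its stalks are taken at henselian valuation rings whose value groups are quotients of that of $V$. They vanish by (V3), so the sheaf vanishes. ∎

For a morphism $U\to W$ in $\mathrm{Sch}$, define
$$H(U\to W)=\operatorname*{colim}_{U\to\bar U\to W}\mathrm{fib}\big(G(\bar U)\to G(U)\big).$$
The colimit is filtered, and runs over the factorisations with $\bar U\to W$ proper. This is a presheaf on the arrow category of $\mathrm{Sch}$. It has three properties.

- **(H1)** It is unchanged if $W$ is replaced by a proper $W$-scheme through which $U$ factors.
- **(H2)** If $U$ is a schematically dense open in some $\bar U$ proper over $W$, it suffices to use the blow-ups of $\bar U$ in centres disjoint from $U$. This is the Raynaud–Gruson theorem [St, Tag 081T].
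- **(H3)** It satisfies Mayer–Vietoris for open covers of $W$. This follows from (H2), since centres extend from open subschemes by taking closures.

We also write $H(A\to W)$ when $A$ is a *finite complex* of $W$-schemes, that is, a presheaf of spectra on $\mathrm{Sch}/W$ built from representables by finitely many shifts and cones.

In presheaves of spectra, put
$$T=\mathrm{fib}(\{0,\infty\}\to\mathbb P^1).$$
Let $\sigma:T\to\{0,\infty\}\to\mathbf 1$ be the projection to the summand of $0$. By (M2), $\sigma$ acquires a section in $\mathrm{MS}_k$. A class $x$ on $A$ satisfies $\sigma^*x=0$ on $T\otimes A$ exactly when some class on $\mathbb P^1\times A$ restricts to $x$ at $0$ and to zero at $\infty$.

**Extracting a root of a boundary divisor.** Let $U\subset W$ be open, and let $D\subset W$ be an effective Cartier divisor disjoint from $U$. Let $\lambda$ be the coordinate on $\mathbb P^1$. Let $B$ be the blow-up of $\mathbb P^1\times W$ in the intersection of the divisors $\mathbb P^1\times D$ and $p[0]\times W$.

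Locally on $B$, the exceptional ideal is the ideal of one of these two divisors. Let $B_0$ be the open set where it is the first and $\lambda\ne\infty$. Let $B_\infty$ be the open set where it is the second. These cover $B$. Put
$$W[D]=B_0\cap B_\infty.$$
The preimage of $U$ in $W[D]$ is $\mathbb G_m\times U$. On $W[D]$, the ideal of $D$ is generated by $\lambda^p$.

**Lemma 6.3.** *Let $A$ be a finite complex of $U$-schemes. If $x\in\pi_iH(A\to W)$ restricts to zero in $H(\mathbb G_m\times A\to W[D])$, then $\sigma^*x=0$ in $H(T\otimes A\to W)$.*

*Proof.* By (H1), $H(\mathbb P^1\times A\to W)=H(\mathbb P^1\times A\to B)$. By (H3), the pullback of $x$ over $B_0$ and the zero class over $B_\infty$ glue to a class $y$ in this spectrum.

The open set $B_\infty$ misses $0\times U$. So the closure of $0\times U$ in $B$, which is proper over $W$, lies in $B_0$. By (H1), $H(0\times A\to B_0)=H(A\to W)$, and therefore $y|_0=x$. In the same way, the closure of $\infty\times U$ lies in $B_\infty$, and $y|_\infty=0$. ∎

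Write $H(U)=H(U\to\operatorname{Spec}k)$.

**Lemma 6.4.** *The colimit of the presheaves $\underline{\mathrm{Hom}}(T^{\otimes n},H)$ along $\sigma^*$ is zero.*

*Proof.* Let $U\in\mathrm{Sch}$, $A=T^{\otimes n}\otimes U$ and $x\in\pi_*H(A)$. We must kill $x$ by a power of $\sigma^*$. The object $A$ is a finite complex of closed subschemes of $U_0=(\mathbb P^1)^n\times U$. Choose a projective scheme $W_0$ in which $U_0$ is the complement of an effective Cartier divisor. Then $H(A)=H(A\to W_0)$.

*Step 1: a tower.* Given $U_i\subset W_i$, choose a closed subscheme $Z_i\subset W_i$ disjoint from $U_i$. Let $D_i$ be the exceptional divisor of its blow-up, and put
$$W_{i+1}=(\mathrm{Bl}_{Z_i}W_i)[D_i],\qquad U_{i+1}=\mathbb G_m\times U_i.$$
As $k$ is countable, each $W_i$ has countably many closed subschemes. So we can arrange that every closed subscheme of any $W_i$ that is disjoint from $U_i$ pulls back to some $Z_j$. Its ideal is then generated by a $p$-th power on $W_{j+1}$.

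*Step 2: classes die in the tower.* Let $C\subset U_0$ be closed. Put $C_i=\mathbb G_m^i\times C$, and let $\bar C_i$ be its schematic closure in $W_i$. We claim that $\operatorname{colim}_iH(C_i\to W_i)=0$.

By (H2), a class at stage $i$ lives on a blow-up of $\bar C_i$ with centre disjoint from $C_i$. For large $j$, the ideal of the centre is invertible on $\bar C_j$, so $\bar C_j\to\bar C_i$ factors through that blow-up. It therefore suffices to prove
$$\operatorname*{colim}_j\mathrm{fib}\big(G(\bar C_j)\to G(C_j)\big)=0.$$
This colimit is the spectrum of global sections of a sheaf on the spectral space $\lim_j\bar C_j$, since quasi-compact opens and their finite covers come from finite stages. The sheaf is bounded above. Its stalks are $\mathrm{fib}(G(O)\to G(O[1/t]))$. Here $O$ is a colimit of local rings of the $\bar C_j$, and $t$ is a local equation of the boundary of $W_0$.

The element $t$ is a nonzerodivisor in $O$. A finitely generated ideal of $O$ containing a power of $t$ comes from a closed subscheme of some $W_j$ disjoint from $U_j$. By Step 1, it is generated by a $p$-th power. So the stalks vanish by Lemma 6.2, and the claim follows.

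*Step 3: conclusion.* By Step 2 and exactness, $x$ dies in $H(\mathbb G_m^r\times A\to W_r)$ for some $r$. We show by induction on $r$ that this implies $(\sigma^*)^rx=0$, for any tower and any finite complex over $U_0$. The case $r=0$ is trivial. Otherwise, by induction, $(\sigma^*)^{r-1}x$ restricts to zero in $H(\mathbb G_m\times(T^{\otimes r-1}\otimes A)\to W_1)$. Now apply (H1) and Lemma 6.3. ∎

*Proof of Theorem 6.1.* Let $G^{\mathrm{pr}}$ be the left Kan extension of the restriction of $G$ to projective schemes. Then $H=\mathrm{fib}(G^{\mathrm{pr}}\to G)$. The presheaf $G^{\mathrm{pr}}$ is built from projective schemes by shifts and colimits, so $\mathcal M(G^{\mathrm{pr}})\in\mathrm{SH}(k)$.

Write $H$ as a filtered colimit of compact presheaves $A$. By Lemma 6.4, each composite $T^{\otimes n}\otimes A\to A\to H$ is null for large $n$. By (5.1), $\mathcal M$ sends the first arrow to a map with a section. So each $\mathcal M(A)\to\mathcal M(H)$ is null. Since $\mathrm{MS}_k$ is compactly generated, $\mathcal M(H)=0$. Therefore
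$$E\otimes\Sigma^\infty F\simeq\mathcal M(G)\simeq\mathcal M(G^{\mathrm{pr}})\in\mathrm{SH}(k).\qquad∎$$

## 7. Checking the criterion

Throughout, $V$ is a henselian valuation ring over $k$, with fraction field $K$.

**Differential forms.** The cotangent complex of $V/k$ is a flat module in degree $0$ [GR, Theorem 6.5.8, Corollary 6.5.21]. Hence $\mathbf L\Omega^n(V)=\Omega^n_V$, and this module is torsion-free. By a theorem of Gabber, the Cartier isomorphism holds for $V$ [KST, Corollary A.4]. Write $Z\Omega^n$ and $B\Omega^n$ for closed and exact forms. Induction on $n$, using
$$0\to B\Omega^n\to Z\Omega^n\to\Omega^n\to0,\qquad0\to Z\Omega^n\to\Omega^n\to B\Omega^{n+1}\to0,$$
gives $\mathbf LZ\Omega^n(V)=Z\Omega^n_V$ and $\mathbf LB\Omega^n(V)=B\Omega^n_V$. So these sheaves satisfy (V1).

They also satisfy (V2). By the same sequences, it suffices to treat $\Omega^n$. The kernel $N$ of the surjection $\Omega^n_V\to\Omega^n_{V/\mathfrak p}$ is generated by $\mathfrak p\Omega^n_V$ and $d\mathfrak p\wedge\Omega^{n-1}_V$. For $s\notin\mathfrak p$ we have $\mathfrak p=s^p\mathfrak p$ and $d(s^py)=s^pdy$. So $s$ acts bijectively on $N$. Thus $N=N_{\mathfrak p}$, which is the kernel of $\Omega^n_{V_{\mathfrak p}}\to\Omega^n_{\kappa(\mathfrak p)}$.

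**Rigid sheaves.** Call $Q$ *rigid* if $Q(P)\cong Q(\kappa_P)$ for every henselisation $P$ of a local ring of a smooth scheme, where $\kappa_P$ is the residue field. The same then holds for all ind-smooth henselian local $P$.

One can compute $\mathbf LQ(V)$ as $|Q(P_\bullet)|$, where $P_\bullet$ is a simplicial resolution by ind-smooth algebras and each $P_n\to V$ is a henselian surjection [EHKSY, proof of Proposition A.0.1]. So $\mathbf LQ(V)=Q(\kappa_V)$ for rigid $Q$. Since $V/\mathfrak p$ and $V_{\mathfrak p}$ are henselian, rigid sheaves satisfy (V1) and (V2).

**Proposition 7.1.** *The sheaf $\nu(n)=\mathbf K^M_n/p$ satisfies (V1)–(V3), and $\mathbf L\nu(n)(V)\to\nu(n)(K)$ is injective.*

*Proof.* By the Bloch–Kato–Gabber theorem and its sheaf version [GL], there is an exact sequence
$$0\to\nu(n)\xrightarrow{\mathrm{dlog}}Z\Omega^n\xrightarrow{1-C^{-1}}Z\Omega^n/B\Omega^n\to\tilde\nu(n)\to0.\tag{7.1}$$
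The cokernel $\tilde\nu(n)$ is also that of $1-C^{-1}:\Omega^n\to\Omega^n/B\Omega^n$, and it is rigid [CMM, §4]. So the last three terms satisfy (V1) and (V2), and $\nu(n)$ satisfies (V2).

The spectrum $\mathbf L\nu(n)(V)$ is connective and has a right resolution by discrete groups. So it is discrete and embeds in $Z\Omega^n_V\subset\Omega^n_K$.

If the value group is $p$-divisible, then $K^\times=V^\times K^{\times p}$. So $\nu(n)(K)$ is generated by symbols of units of $V$, and these lift to $\mathbf L\nu(n)(V)$. This gives (V3). ∎

**Proposition 7.2.** *If $p=2$, the Witt sheaf $\mathbf W=\mathbf K_{-1}$ satisfies (V1)–(V3).*

*Proof.* We use a ring introduced by Kato [Ka]; see also [DMP]. For a smooth algebra $P$, put $\mathcal D(P)=P\otimes_{P^2}P$, a $P$-algebra through the left factor. Let $J$ be the kernel of multiplication, and put $\delta a=1\otimes a+a\otimes1$. In étale coordinates $x_i$,
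$$\mathcal D(P)=P[\delta x_i]/((\delta x_i)^2),\qquad J^n/J^{n+1}=\Omega^n.$$

*Step 1: a filtered Cartier isomorphism.* Let $\Delta=1+\mathrm{swap}$ on $\mathcal D$, so $\Delta^2=0$. Put $\mathcal Z^n=J^n\cap\ker\Delta$ and $\mathcal B^n=J^n\cap\operatorname{im}\Delta$. For a set of indices $I$, write $x_I$ and $\delta x_I$ for the products of the $x_i$ and of the $\delta x_i$ over $I$. Then $\Delta(a\,\delta x_I)=\delta a\,\delta x_I$. So $\Delta$ raises the filtration by one and induces $d$.

The formula $\varphi(a\otimes b)=a^2b\otimes b$ defines a natural ring map $\mathcal D\to\mathcal Z^0/\mathcal B^0$. It sends $a\,\delta x_I$ to the class of $a^2x_I\,\delta x_I\in\mathcal Z^{|I|}$, so it lifts $C^{-1}$. By the Cartier isomorphism, every closed $n$-form therefore lifts to $\mathcal Z^n$.

Suppose $y\in J^j$ with $j<n$, and $\Delta y\in J^{n+1}$. The leading term of $y$ is closed. Subtracting a lift of it moves $y$ into $J^{j+1}$ without changing $\Delta y$. Hence $\mathcal B^{n+1}=\Delta J^n$. The filtration is finite on each smooth scheme, so we obtain
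$$\mathcal Z^n/\mathcal Z^{n+1}=Z\Omega^n,\quad\mathcal B^n/\mathcal B^{n+1}=B\Omega^n,\quad J^n/\mathcal Z^n\cong\mathcal B^{n+1},\quad\varphi:J^n\cong\mathcal Z^n/\mathcal B^n.\tag{7.2}$$

*Step 2: a resolution.* The elements $[u]=\eta^{-1}\delta u/u$ of $\mathcal D[\eta^{\pm1}]$ satisfy the Milnor–Witt relations. Indeed, $1+\eta[u]=u^{-1}\otimes u$ is multiplicative in $u$, $(\delta u)^2=0$, and $2=0$. Lemma 4.1 gives a map $e:\mathbf W\to\mathcal D$ with $e\langle u\rangle=u^{-1}\otimes u$. This element is fixed by the swap and by $\varphi$.

Let $\mathbf I^n=\eta^{n+1}\mathbf K_n\subset\mathbf W$. Checking on function fields, we get complexes
$$\mathbf I^n\xrightarrow{e}\mathcal Z^n\xrightarrow{1-\varphi}\mathcal Z^n/\mathcal B^n.$$
The composite $\mathbf K^M_n/2\twoheadrightarrow\mathbf I^n/\mathbf I^{n+1}\to\Omega^n$ is $\mathrm{dlog}$, so $\mathbf I^n/\mathbf I^{n+1}=\nu(n)$. The graded pieces of these complexes are thus the first three terms of (7.1). Also, $\mathbf I^n$ vanishes on schemes of dimension $<n$ [Ka]. We obtain exact sequences
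$$0\to\mathbf I^n\to\mathcal Z^n\to\mathcal Z^n/\mathcal B^n\to Q^n\to0.\tag{7.3}$$
Here $Q^n$ is filtered by the $\tilde\nu(j)$ with $j\ge n$, finitely on each smooth scheme. So $Q^n$ is rigid.

*Step 3: vanishing.* Suppose $K$ has finite transcendence degree $d$ over $k$, and let $n>d$. Then $J^n(K)=0$ and $\Omega^n_V=0$. We omit $V$ from the notation.

Derived tensor products commute with sifted colimits, so $\mathbf L\mathcal D=V\otimes^{\mathbf L}_VV$, with both structure maps Frobenius. Frobenius is flat on $V$, so this is a flat $V$-module. Since $\mathbf L(\mathcal D/J^n)$ is discrete, $\mathbf LJ^n$ is a submodule of it. This submodule becomes $J^n(K)=0$ after tensoring with $K$. So $\mathbf LJ^n=0$, and likewise $\mathbf LJ^{n+1}=0$. Now (7.2) gives
$$\Sigma\,\mathbf L\mathcal Z^n\simeq\mathbf L\mathcal B^{n+1}\simeq\mathbf L\mathcal Z^{n+1}\simeq\mathbf L\mathcal Z^n.$$
A connective spectrum equivalent to its own suspension is zero, so $\mathbf L\mathcal Z^n=0$. By (7.3), $\mathbf L\mathbf I^n\simeq\Sigma^{-2}\mathbf LQ^n$. The left side is connective and $\mathbf LQ^n$ is discrete. Hence $\mathbf L\mathbf I^n=0$.

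*Step 4: conclusion.* In transcendence degree at most $d$, the functor $\mathbf L\mathbf W$ is therefore a finite extension of the $\mathbf L\nu(j)$. By Proposition 7.1, (V1) and (V2) hold there, and $\mathbf L\mathbf W(V)\to\mathbf W(K)$ is injective.

A general $V$ is the filtered union of the henselian valuation rings $V\cap K'$, where $K'$ has finite transcendence degree and is algebraically closed in $K$. So these three properties hold for all $V$. Finally, if $K^\times=V^\times K^{\times2}$, then $\mathbf W(K)$ is generated by the $\langle u\rangle$ with $u\in V^\times$. This gives (V3). ∎

## 8. Proofs of the main results

**Lemma 8.1.** *Let $k$ be as in §§4–7. Let $A=\mathbf K/(p,\eta)$, the quotient taken in the heart. If $p=2$, one may also take $A=\mathbf K[\eta^{-1}]$. Then $\Phi\otimes A=0$.*

*Proof.* In both cases $A\in\mathrm{SH}(k)$. Its terms $A_n$ are $\nu(n)$ in the first case and $\mathbf W$ in the second. By Theorem 6.1 and §7, $R\otimes\Sigma^\infty A_n\in\mathrm{SH}(k)$.

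The free $\mathrm{Sym}(\mathbb G)$-module on a sheaf $F$ in degree $j$ has image $\mathbb G^{-j}\otimes\Sigma^\infty F$ in $\mathrm{MS}_k$. So the bar resolution builds $A$ by colimits from the objects $\mathbb G^m\otimes\Sigma^\infty A_n$. Hence $R\otimes A$ is $\mathbb A^1$-invariant, and so is $\Phi\otimes A=\mathrm{fib}(A\to R\otimes A)$. But $L(\Phi\otimes A)=0$. ∎

*Proof of Theorem A.* **The field $k=\mathbb F_p(t^{1/p^\infty})$.** By Theorem 3.4, $\Phi$ is bounded below. Hence so is
$$\Psi=\Phi\otimes\mathrm{cofib}(p)\otimes\mathrm{cofib}(\eta).$$
Suppose $\Psi\ne0$, and let $M$ be its lowest nonzero homotopy object. By Theorem 4.2, $\mathbf K$ is the unit of the heart. So $M/(p,\eta)$ is a homotopy object of $\Psi\otimes\mathbf K/(p,\eta)$, and it vanishes by Lemma 8.1. But $p^2$ and $\eta^2$ act as zero on $M$, so $M=0$. This is a contradiction, and so $\Psi=0$.

Thus $p$ acts invertibly on $\Phi\otimes\mathrm{cofib}(\eta)$. By Burghardt's theorem, $\Phi[1/p]=0$. So $\Phi\otimes\mathrm{cofib}(\eta)=0$, and $\eta$ acts invertibly on $\Phi$.

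Suppose $\Phi\ne0$, and now let $M$ be its lowest nonzero homotopy object.

- If $p$ is odd, then $4\eta=0$ in $\mathbf K$, because the Witt ring of $\mathbb F_p$ has order $4$. So $4M=0$. Since also $M[1/p]=0$, we get $M=0$.
- If $p=2$, then $M=M[\eta^{-1}]$ is a homotopy object of $\Phi\otimes\mathbf K[\eta^{-1}]$. It vanishes by Lemma 8.1.

Both cases are contradictions. So $\Phi=0$, and $\mathbf 1_k$ is $\mathbb A^1$-invariant.

**Descent to $\mathbb F_p$.** Let $F$ be a term of $\underline{\mathrm{Hom}}((\mathbb A^1,0),\mathbf 1)\in\mathrm{MS}_{\mathbb F_p}$. Let $y\in\pi_iF(X)$, with $X$ smooth of finite type. By continuity and the case just proved, $y$ dies over some field $\mathbb F_p(t^{1/p^r})$. This is a rational function field, so $y$ dies on $X\times(\mathbb A^1-Z)$ for some finite closed subset $Z$.

Apply Mayer–Vietoris to $\mathbb P^1=\mathbb A^1\cup(\mathbb P^1-Z)$. The pullback of $y$ to $X\times\mathbb A^1$ extends to a class on $X\times\mathbb P^1$ that vanishes at $\infty$. By (M2), that pullback is zero. Restricting to $X\times0$ gives $y=0$. So $\mathbf 1_{\mathbb F_p}$ is $\mathbb A^1$-invariant.

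**Regular schemes.** The result follows for smooth $\mathbb F_p$-schemes by pullback. By Popescu's theorem, a regular noetherian $\mathbb F_p$-algebra is a filtered colimit of smooth ones. Continuity and Zariski locality finish the proof. ∎

*Proof of Corollary B.* By Theorem A, or by [Bu] in characteristic $0$, we have $\mathbf 1_S\in\mathrm{SH}(S)$.

1. The subcategory $\mathrm{SH}(S)$ is closed under colimits and under tensoring with dualizable objects. Smooth projective schemes are dualizable, and $\mathrm{MGL}$ is a colimit of dualizable objects [AHI2, Theorem 1.1 and §7].
2. Use the full embedding $\mathrm{SH}(S)\subset\mathrm{MS}_S$, Park's equivalence [P2, Theorem 1.1], and Morel's computation [Mo].
3. This holds for modules over $L\mathbf 1_S$ by [AHI2, §6]. Every object is now such a module. ∎
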